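\documentclass[12pt, a4paper, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\Eb}{\mathbf{E}\,}
\newcommand{\id}{\mathrm{id}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Gc}{\mathcal{G}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Noise sensitivity and the Liouville property]{Noise sensitivity and the Liouville property for random walks on groups}
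\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that all events determined by the position of a finitely supported random walk on a group are noise sensitive if and only if the walk is Liouville and the subgroup it visits at multiples of its period has finite abelianization. Whenever this abelianization is finite, we prove the conjecture of Benjamini and Brieussel that entropy noise sensitivity is equivalent to the Liouville property. On hyperbolic groups, by contrast, the harmonic measure of the noised pair has a dimension drop at every noise level below one.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be an infinite group and $\mu$ be an {\bf admissible} probability measure on $\Gamma$, i.e., its support is finite and generates $\Gamma$ as a semigroup.
We consider random walks on product groups whose first coordinate is a $\mu$-random walk, and estimate how much dependence between the coordinates is left at time $n$.
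The results are stated first for a walk and its noised copy, and then for general couplings.

For $\rho\in[0,1]$, let
\[
\pi^\rho:=\rho\,\mu\times\mu+(1-\rho)\mu_{\mathrm{diag}},
\]
where $\mu_{\mathrm{diag}}$ is the image of $\mu$ on the diagonal of $\Gamma\times\Gamma$.
The $\pi^\rho$-random walk $(w_n,w_n^\rho)$ consists of a $\mu$-random walk $w_n$ and of the walk obtained by resampling each of its increments independently with probability $\rho$.
If $\Gamma$ is non-elementary hyperbolic, then this pair has a harmonic measure $\nu_{\pi^\rho}$ on $\partial\Gamma\times\partial\Gamma$.
Tanaka \cite{TanakaDC} proved that it satisfies dimension conservation.
His formula for the conditional measures $\nu^\eta_{\pi^\rho}$ over the marginal $\nu_\mu$ \cite[Example 1.5]{TanakaDC} can be written in terms of Shannon entropy as
\begin{equation}\label{Eq:ratio}
\frac{\dim\nu_{\pi^\rho}^\eta}{\dim\nu_\mu}=\lim_{n\to\infty}\frac{H(w_n^\rho\mid w_n)}{H(w_n)}\quad\text{for $\nu_\mu$-almost every $\eta$}.
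\end{equation}
The ratio on the right makes sense on every group, even when there is no boundary on which to measure a dimension.
Benjamini and Brieussel \cite{BB} call the walk {\bf entropy noise sensitive} if it tends to $1$ for all $\rho\in(0,1)$.
They showed that such a walk is {\bf Liouville}, i.e., all bounded $\mu$-harmonic functions are constant, and they conjectured the converse \cite[Theorem 1.2 and Conjecture 1.7]{BB}.
They verified it for abelian groups and for the switch-walk-switch measure on $\Z/2\Z\wr\Z$.

Let $\mu_n$ be the $n$-fold convolution of $\mu$, and $p:=\gcd\{n\ge1:\mu_n(\id)>0\}$ be the period.
The {\bf period subgroup}
\[
\Gamma_0:=\bigcup_{k\ge1}\supp\mu_{kp}
\]
has index $p$ in $\Gamma$; it is $\Gamma$ itself if $\mu$ is aperiodic.
Our first result proves the conjecture for every walk whose period subgroup has no homomorphism onto $\Z$.
In particular, it holds for all admissible measures on all torsion groups and on all simple groups.

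\begin{theorem}\label{Thm:entropy}
Let $\mu$ be an admissible probability measure on $\Gamma$ such that $\Gamma_0$ has finite abelianization.
For every $\rho\in(0,1)$ there exists a constant $C$ such that for all $n\ge1$,
\[
0\le 1-\frac{H(w_n^\rho\mid w_n)}{H(w_n)}\le C\,\frac{H(w_n)}{n}.
\]
In particular, the walk is entropy noise sensitive if and only if it is Liouville.
\end{theorem}

Benjamini and Brieussel expected that homomorphisms onto $\Z$ and the failure of the Liouville property are the only obstructions to noise sensitivity; see \cite[Section 1]{BB} and \cite[Section 3.3.4]{Kalai}.
The next result confirms this, on all groups, for noise sensitivity in the original sense of Benjamini, Kalai and Schramm \cite{BKS}.
The {\bf maximal correlation} $R(X,Y)$ of two random variables is the supremum of $\Cov(f(X),g(Y))$ over real functions with $\Var f(X)\le1$ and $\Var g(Y)\le1$.

\begin{theorem}\label{Thm:characterization}
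For every admissible probability measure $\mu$ on $\Gamma$, the following are equivalent:
\begin{enumerate}
\item For every $\rho\in(0,1)$ and every sequence of subsets $E_n$ of $\Gamma$,
\[
\Pb(w_n\in E_n,\ w_n^\rho\in E_n)-\Pb(w_n\in E_n)^2\to0\quad\text{as $n\to\infty$}.
\]
\item For every $\rho\in(0,1)$, it holds that $R(w_n,w_n^\rho)\to0$ as $n\to\infty$.
\item The walk is Liouville and $\Gamma_0$ has finite abelianization.
\end{enumerate}
\end{theorem}

The walk is called {\bf $\ell^1$-noise sensitive} if $\|\pi^\rho_n-\mu_n\times\mu_n\|_\TV\to0$ for all $\rho\in(0,1)$.
This implies (1) above.
The two theorems therefore give the following implication, which was predicted in \cite{BB} and proved there under an additional homogeneity assumption on the entropy.

\begin{corollary}\label{Cor:implication}
Every $\ell^1$-noise sensitive random walk with an admissible step distribution is entropy noise sensitive.
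\end{corollary}

The $\ell^1$-noise sensitive walks found in \cite{BB, TanakaWeyl, BrieusselTanaka} are on virtually abelian groups.
In that class, Brieussel and Tanaka \cite{BrieusselTanaka} showed that homomorphisms onto $\Z$ are the only obstruction for aperiodic walks with finite second moment.
For finitely supported walks, a bound on the entropy is enough.

\begin{theorem}\label{Thm:TV}
Let $\mu$ be an admissible probability measure on $\Gamma$ with $H(w_n)=o(n^{2/3})$.
Then the walk is $\ell^1$-noise sensitive if and only if $\Gamma_0$ has finite abelianization.
\end{theorem}

These results come from estimates for random walks on a product $\Gamma\times\Gamma^\star$, where $\Gamma^\star$ is another group.
Let $I(X;Y)$ denote the mutual information, and let
\[
H(n):=H(w_n),\qquad \beta_n:=H(n)-H(n-1).
\]
The same quantities for the second coordinate are denoted by $H^\star(n)$ and $\beta_n^\star$.

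\begin{theorem}\label{Thm:product}
Let $\pi$ be a finitely supported probability measure on $\Gamma\times\Gamma^\star$ with marginals $\mu$ and $\mu^\star$ such that $\supp\pi=\supp\mu\times\supp\mu^\star$.
Suppose that $\mu$ is admissible and that its period subgroup has finite abelianization.
There exists a constant $C$ such that the $\pi$-random walk $(w_n,w_n^\star)$ satisfies for all $n\ge1$,
\begin{equation}\label{Eq:main}
I(w_n;w_n^\star)\le C\,\frac{H(n)^2}{n}\quad\text{and}\quad R(w_n,w_n^\star)^2\le C\,\frac{H(n)}{n}.
\end{equation}
If $\mu^\star$ satisfies the same assumptions as $\mu$, then moreover
\begin{equation}\label{Eq:mainTV}
\|\pi_n-\mu_n\times\mu_n^\star\|_\TV^2\le C\,\frac{H^\star(n)}{n}\sum_{j=1}^n\beta_j\beta_j^\star.
\end{equation}
\end{theorem}

Finally we return to hyperbolic groups.
The limit \eqref{Eq:ratio} is positive for $\rho>0$ by \cite[Theorem 1.4]{TanakaDC}, and it is less than $1$ for small $\rho$; see \cite{BB, TanakaNonNS}.
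B\'enard and Tanaka \cite[Section 1.1]{BenardTanaka} asked, for measures with finite first moment, whether the dimension drops for all $\rho<1$.
We answer this for admissible measures.
Let $h(\pi):=\lim_{n\to\infty}H(\pi_n)/n$ denote the asymptotic entropy.

\begin{theorem}\label{Thm:hyperbolic}
Let $\mu$ be an admissible probability measure on a non-elementary hyperbolic group.
For every $\rho\in[0,1)$, it holds that $h(\pi^\rho)<2h(\mu)$.
Consequently, $\dim\nu_{\pi^\rho}<2\dim\nu_\mu$, and $\dim\nu^\eta_{\pi^\rho}<\dim\nu_\mu$ for $\nu_\mu$-almost every $\eta$.
\end{theorem}

\begin{example}\label{Ex:Liouville}
On a torsion group of subexponential growth, every admissible measure is Liouville.
Hence it is entropy noise sensitive and satisfies (1) and (2) in Theorem \ref{Thm:characterization}.
The same holds for every symmetric aperiodic admissible measure on $\Z/2\Z\wr(D_\infty\times D_\infty)$, where $D_\infty$ is the infinite dihedral group.
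Indeed, this group has finite abelianization, and the walk is Liouville since its projection to the base is recurrent \cite{KV}.

On $D_\infty$ itself, the period subgroup is $\Z$ for the simple random walk and $D_\infty$ for the lazy one.
This accounts for the difference between the two walks found in \cite[Theorem 1.4]{BB}.
\end{example}

\begin{example}\label{Ex:growth}
Let $\mu$ be symmetric and admissible, and suppose that balls of radius $r\ge1$ have at most $\exp(Cr^a)$ elements for some $a\in(0,4/5)$.
Let $|\cdot|$ be the word length for $\supp\mu$.
The bound $\mu_n(x)\le2e^{-|x|^2/2n}$ of \cite{Carne} gives $\Eb|w_n|^2\le2n(H(n)+\log2)$, while $H(n)\le\log(n+1)+C\,\Eb|w_n|^a$.
Thus $H(n)=O(n^{a/(2-a)})=o(n^{2/3})$, and Theorem \ref{Thm:TV} applies.
One instance is the first Grigorchuk group, for which $a=0.77$ is allowed \cite{Bartholdi}; this is \cite[Conjecture 1.6]{BB}.

Matte Bon \cite{MatteBon} constructed finitely generated infinite simple groups, from minimal subshifts of linear complexity, on which $H(n)\le n^{1/2+o(1)}$ for all symmetric admissible measures.
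These walks are also $\ell^1$-noise sensitive.
\end{example}

\subsection*{Outlines of proofs}
The information which $w_n$ carries about its first increment is $\beta_n$ \cite{KV}.
Equivalently, a translation on one side moves $\mu_{n-1}$ by about $\beta_n$ in squared Hellinger distance; inequalities of this kind are used in \cite{ErschlerKarlsson, BDKY}.
An increment in the middle of the product is hidden from both sides, and our main observation is that the two effects multiply.
The reason is the classical fact that the augmentation ideal of the real group algebra equals its square when the abelianization is finite.
A change of one increment is then a combination of terms $(\delta_a-\delta_{a'})*(\delta_b-\delta_{b'})$.
The first factor is absorbed by the earlier increments, and the second by the later ones.

For mutual information, we reveal the increments shared by the two coordinates one at a time and sum the resulting products.
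For maximal correlation, we use one of the two factors to gain $H(n)/n$ and keep the other for orthogonality.
This gives a bound on each level of the Fourier spectrum, analogous to the revealment inequality of Schramm and Steif \cite{SS}.
For total variation, we combine the two arguments through a convex potential.
The product estimate alone would stop at entropy $o(\sqrt n)$, and the potential supplies a third small factor.

On a hyperbolic group we follow B\'enard and Tanaka \cite{BenardTanaka} in reading a statistic of the increments from a geodesic.
They use a homomorphism; we use a quasimorphism, whose fluctuations along random walks were studied in \cite{BH}.
The mutual information at time $n$ turns out to be at least a power of $n$, whereas $H(n)$ differs from $nh(\mu)$ by $O(\log n)$.

\subsection*{Organization}
Section \ref{Sec:pre} collects facts on entropy and couplings.
Section \ref{Sec:two} proves the two-sided estimate.
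Section \ref{Sec:upper} proves Theorem \ref{Thm:product} and deduces Theorems \ref{Thm:entropy}, \ref{Thm:characterization} and \ref{Thm:TV}.
Section \ref{Sec:drop} proves Theorem \ref{Thm:hyperbolic}.

\subsection*{Notation}
The letters $c$ and $C$ stand for positive constants which may change between occurrences.
They may depend on the groups and the step distributions, but never on $n$.
For a measure $P$ on $\Gamma$ and $g\in\Gamma$, we write $gP:=\delta_g*P$ and $Pg:=P*\delta_g$.
For a real function $u$ on a finite set, $\osc u:=\max u-\min u$.

\section{Preliminaries}\label{Sec:pre}

\subsection{The period subgroup}\label{Sec:period}
Let $\mu$ be admissible.
The length modulo $p$ of a word in $\supp\mu$ depends only on the element it represents, as one sees by appending a word for the inverse.
This defines a homomorphism from $\Gamma$ onto $\Z/p\Z$ with kernel $\Gamma_0$.
Further, $\mu_{kp}(\id)>0$ for all large $k$.
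Hence for every large multiple $q$ of $p$, the set $\supp\mu_q$ contains $\id$ and $\supp\mu_p$, and it generates $\Gamma_0$ as a semigroup.
In particular, $\Gamma_0$ is finitely generated, and its abelianization is finite if and only if it has no nonzero homomorphism to $\R$.

\subsection{Entropy and translations}
In the rest of this section, $\mu$ is any probability measure with finite support $S$.
Let $m:=\min_{g\in S}\mu(g)$.
For probability measures $P$ and $Q$, let
\[
D(P,Q):=\sum_z\frac{(P(z)-Q(z))^2}{P(z)+Q(z)}\quad\text{and}\quad\chi^2(P,Q):=\sum_z\frac{(P(z)-Q(z))^2}{Q(z)},
\]
where $0/0:=0$.
Both are invariant under left and right translations.
Suppose that $x$ has law $\mu$, that $Z$ has law $P_g$ given $x=g$, and let $\overline P:=\sum_g\mu(g)P_g$.
Then
\begin{equation}\label{Eq:info}
\frac m4\max_{g,h\in S}D(P_g,P_h)\le I(x;Z)\le\sum_{g\in S}\mu(g)\chi^2(P_g,\overline P).
\end{equation}
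Indeed, $I(x;Z)$ is the $\mu$-average of the relative entropies of $P_g$ with respect to $\overline P$.
The relative entropy of $P$ with respect to $Q$ lies between $\|\sqrt P-\sqrt Q\|_2^2$ and $\chi^2(P,Q)$.
The left inequality follows from $D(P,Q)\le2\|\sqrt P-\sqrt Q\|_2^2$ and the triangle inequality in $\ell^2$.
For a probability measure $P$ on $\Gamma$, let
\[
\Delta_L(P):=\max_{g,h\in S}D(gP,hP)\quad\text{and}\quad\Delta_R(P):=\max_{g,h\in S}D(Pg,Ph).
\]

Let $x_1,x_2,\dots$ be the increments of the walk, so that $w_n=x_1\cdots x_n$ and $w_0=\id$.
It holds that $\beta_n=I(x_1;w_n)$, and this sequence is non-increasing by the data processing inequality.
Together with \eqref{Eq:info}, this gives
\begin{equation}\label{Eq:beta}
\beta_n\le\frac{H(n)}{n}\quad\text{and}\quad\Delta_L(\mu_{n-1})\le C\beta_n\quad\text{for all $n\ge1$}.
\end{equation}
An admissible measure is Liouville if and only if $H(n)=o(n)$ \cite{Derriennic, KV}.

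\subsection{Revealing the shared increments}\label{Sec:reveal}
Let $\pi$ be a finitely supported probability measure on $\Gamma\times\Gamma^\star$ with marginals $\mu$ and $\mu^\star$ and with $\supp\pi=\supp\mu\times\supp\mu^\star$.
For some $\rho\in(0,1)$, we can write
\[
\pi=\rho\,\mu\times\mu^\star+(1-\rho)\pi_0,
\]
where $\pi_0$ is a probability measure whose marginals are again $\mu$ and $\mu^\star$.
Let $\omega_1,\omega_2,\dots$ be independent, each equal to a blank symbol $\circ$ with probability $\rho$ and to a $\pi_0$-distributed pair otherwise.
If $\omega_i$ is a pair, let $(x_i,x_i^\star):=\omega_i$.
If $\omega_i=\circ$, let $(x_i,x_i^\star)$ be a new sample of $\mu\times\mu^\star$.
These are the increments of a $\pi$-random walk.

Write $\omega_{\le i}:=(\omega_1,\dots,\omega_i)$ and $\omega_{<i}:=\omega_{\le i-1}$.
Note that $w_n$ and $w_n^\star$ are independent given $\omega_{\le n}$.
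Let $A_i$ and $A_i^\star$ be the conditional laws of $w_i$ and of $w_i^\star$ given $\omega_{\le i}$.

\begin{lemma}\label{Lem:alpha}
There exists a non-increasing sequence $\{\alpha_i\}_{i\ge1}$ such that for all $i,n\ge1$,
\[
\Eb\Delta_R(A_{i-1})\le C\alpha_i\quad\text{and}\quad\alpha_1+\dots+\alpha_n\le H(n)/\rho.
\]
\end{lemma}

\begin{proof}
Let $x$ have law $\mu$ and be independent of everything else, and let
\[
\alpha_i:=I(x;w_{i-1}x\mid\omega_{<i}).
\]
The first bound follows from \eqref{Eq:info}.
The pair $(x_1,\omega_1)$ is independent of $x$ and of the later increments and symbols.
Hence data processing gives
\[
\alpha_{i+1}\le I(x;x_2\cdots x_ix\mid\omega_2,\dots,\omega_i)=\alpha_i.
\]
If $\omega_i$ is a pair, then $A_i$ is a translate of $A_{i-1}$; otherwise $A_i=A_{i-1}*\mu$.
Therefore
\[
H(w_i\mid\omega_{\le i})-H(w_{i-1}\mid\omega_{<i})=\rho\alpha_i.
\]
Summing over $i\le n$ yields the second bound.
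\end{proof}

The corresponding sequence for the second coordinate is denoted by $\alpha_i^\star$.

\subsection{Orthogonal decomposition}
A real function $U$ of $x_1,\dots,x_n$ has the Efron--Stein decomposition $U=\sum_{J\subset\{1,\dots,n\}}U_J$; see \cite[Section 8.3]{ODonnell}.
Here $U_J$ depends only on the coordinates in $J$ and has mean zero in each of them, and the $U_J$ are orthogonal in $L^2$.
Let $U^\star$ be a function of $x_1^\star,\dots,x_n^\star$.
Then $\Eb[U_JU^\star_{J'}]=0$ for $J\ne J'$, and the conditional expectation of $U_JU_J^\star$ given $\omega_{\le n}$ vanishes if $\omega_i=\circ$ for some $i\in J$.
Hence by the Cauchy--Schwarz inequality,
\begin{equation}\label{Eq:cov}
|\Cov(U,U^\star)|\le\sum_{J\ne\emptyset}(1-\rho)^{\#J}\|U_J\|_2\|U_J^\star\|_2.
\end{equation}
For the coupling $\pi^\rho$ and $U=f(w_n)$, the same computation gives
\begin{equation}\label{Eq:covnoise}
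\Cov\big(f(w_n),f(w_n^\rho)\big)=\sum_{J\ne\emptyset}(1-\rho)^{\#J}\|U_J\|_2^2.
\end{equation}

\section{A two-sided estimate}\label{Sec:two}

\subsection{Rigid supports}

\begin{definition}
Let $S$ be a finite subset of $\Gamma$.
A {\bf rectangle} in $S$ is a quadruple $(a,a',b,b')\in\Gamma^4$ such that $ab$, $a'b$, $ab'$ and $a'b'$ belong to $S$.
For such a quadruple and for $u:S\to\R$, let
\[
\square u:=u(ab)-u(a'b)-u(ab')+u(a'b').
\]
The set $S$ is {\bf rigid} if every $u$ with $\square u=0$ for all rectangles is constant.
\end{definition}

The number $\square u$ depends only on the four products, so it suffices to consider a fixed finite family of rectangles.
If $S$ is rigid, then $\osc u$ and $\max|\square u|$ are seminorms on $\R^S$ with the same kernel.
Hence there is a constant $C$ depending only on $S$ such that
\begin{equation}\label{Eq:rigid}
\osc u\le C\max|\square u|\quad\text{for all $u:S\to\R$}.
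\end{equation}

\begin{lemma}\label{Lem:rigid}
If $\mu$ is admissible and $\Gamma_0$ has finite abelianization, then $\supp\mu_k$ is rigid for all large $k$.
\end{lemma}

\begin{proof}
Fix $q$ as in Section \ref{Sec:period} and let $T:=\supp\mu_q$.
For $r\ge1$, let $L_r$ be the space of functions $v:T\to\R$ such that
\[
v(t_1)+\dots+v(t_r)=0\quad\text{whenever $t_1,\dots,t_r\in T$ and $t_1\cdots t_r=\id$}.
\]
Such a function satisfies $v(\id)=0$, and thus $L_{r+1}\subset L_r$.
Suppose that $v$ lies in every $L_r$.
Then $t_1\cdots t_j\mapsto v(t_1)+\dots+v(t_j)$ is well defined on $\Gamma_0$, since the inverse of each element is also a word in $T$.
It is a homomorphism to $\R$, whence $v=0$.
As the spaces are finite dimensional, $L_r=\{0\}$ for some $r\ge2$.

Let $k\ge rq$, and let $u:\supp\mu_k\to\R$ satisfy $\square u=0$ for all rectangles.
Consider $u(s_1\cdots s_k)$ as a function on $(\supp\mu)^k$.
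For each $j$, its mixed differences in the first $j$ and the last $k-j$ variables vanish.
By induction on $j$, there are functions $u_j$ on $\supp\mu$ such that
\[
u(s_1\cdots s_k)=u_1(s_1)+\dots+u_k(s_k).
\]
Take any $rq$ consecutive positions and divide them into $r$ windows of length $q$.
The sum of the $u_j(s_j)$ over the $i$-th window depends only on the product $t\in T$ of the letters in that window.
Write this sum as $c_i+v_i(t)$ with $v_i(\id)=0$.

Placing $t$ and $\id$ in two adjacent windows gives the same product in either order.
Hence all the $v_i$ are equal to a single function $v$.
Comparing $(t_1,\dots,t_r)$, where $t_1\cdots t_r=\id$, with $(\id,\dots,\id)$ shows that $v\in L_r$, and so $v=0$.
Thus $u_j$ is constant for each $j$ among the chosen positions.
Every $j$ belongs to some run of $rq$ positions, and therefore $u$ is constant.
\end{proof}

\subsection{Changing one increment}

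\begin{lemma}\label{Lem:two}
Let $\mu$ be a probability measure with finite rigid support $S$.
There exists a constant $C$ such that the following hold for all finitely supported probability measures $A$ and $B$ on $\Gamma$.
\begin{enumerate}
\item Let $P_g:=A*\delta_g*B$ for $g\in S$, and $\overline P:=A*\mu*B$. Then
\[
\sum_{g\in S}\mu(g)\chi^2(P_g,\overline P)\le C\Delta_R(A)\Delta_L(B).
\]
\item For $f:\Gamma\to\R$, let $V(g):=\sum_zB(z)f(gz)$ for $g\in S$. Then
\[
(\osc V)^2\le C\Delta_L(B)\sum_zB(z)\Var_{g\sim\mu}f(gz).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a rectangle $(a,a',b,b')$, and let $A_\pm:=Aa\pm Aa'$ and $B_\pm:=bB\pm b'B$.
By translation invariance,
\[
\sum_z\frac{A_-(z)^2}{A_+(z)}=D(Aab,Aa'b)\le\Delta_R(A),\qquad
\sum_z\frac{B_-(z)^2}{B_+(z)}=D(abB,ab'B)\le\Delta_L(B).
\]

(1) For $z\in\Gamma$, let $u_z(g):=P_g(z)$.
Then $\square u_z=(A_-*B_-)(z)$, and the Cauchy--Schwarz inequality gives
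\[
(\square u_z)^2\le(A_+*B_+)(z)\cdot\Big(\frac{A_-^2}{A_+}*\frac{B_-^2}{B_+}\Big)(z).
\]
Since $A_+*B_+=P_{ab}+P_{a'b}+P_{ab'}+P_{a'b'}\le(4/m)\overline P$, it follows that
\[
\sum_z\frac{(\square u_z)^2}{\overline P(z)}\le\frac4m\Delta_R(A)\Delta_L(B).
\]
Now $|P_g(z)-\overline P(z)|\le\osc u_z$.
Using \eqref{Eq:rigid} and summing over the finite family of rectangles yields the claim.

(2) It holds that $\square V=\sum_zB_-(z)\big(f(az)-f(a'z)\big)$.
By the Cauchy--Schwarz inequality,
\begin{align*}
(\square V)^2&\le\Delta_L(B)\sum_zB_+(z)\big(f(az)-f(a'z)\big)^2\\
&=\Delta_L(B)\sum_zB(z)\Big\{\big(f(abz)-f(a'bz)\big)^2+\big(f(ab'z)-f(a'b'z)\big)^2\Big\}.
\end{align*}
Each of the last two squares is at most $(2/m)\Var_{g\sim\mu}f(gz)$.
The claim follows from \eqref{Eq:rigid}.
\end{proof}

\section{Upper bounds on the dependence between coordinates}\label{Sec:upper}

In the next three subsections, $\pi$ is as in Section \ref{Sec:reveal} and $\supp\mu$ is rigid.
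We do not assume there that the marginals are admissible.
We use Chebyshev's sum inequality: if $\{a_i\}$ and $\{b_i\}$ are non-increasing, then
\begin{equation}\label{Eq:Chebyshev}
\sum_{i=1}^na_ib_{n+1-i}\le\frac1n\Big(\sum_{i=1}^na_i\Big)\Big(\sum_{i=1}^nb_i\Big).
\end{equation}

\subsection{Mutual information}

\begin{proposition}\label{Prop:info}
It holds that $I(w_n;w_n^\star)\le CH(n)^2/n$ for all $n\ge1$.
\end{proposition}

\begin{proof}
By conditional independence and the chain rule,
\[
I(w_n;w_n^\star)\le I(w_n;\omega_{\le n})=\sum_{i=1}^nI(w_n;\omega_i\mid\omega_{<i}).
\]
Given $\omega_{<i}$, the three factors in $w_n=w_{i-1}\cdot x_i\cdot(x_{i+1}\cdots x_n)$ are independent with laws $A_{i-1}$, $\mu$ and $\mu_{n-i}$.
Moreover, the two outer factors are jointly independent of $(\omega_i,x_i)$.
Hence data processing, \eqref{Eq:info} and Lemma \ref{Lem:two} (1) give
\[
I(w_n;\omega_i\mid\omega_{<i})\le I(w_n;x_i\mid\omega_{<i})\le C\,\Eb[\Delta_R(A_{i-1})]\,\Delta_L(\mu_{n-i}).
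\]
By Lemma \ref{Lem:alpha} and \eqref{Eq:beta}, this is at most $C\alpha_i\beta_{n+1-i}$.
The claim follows from \eqref{Eq:Chebyshev}.
\end{proof}

\subsection{Maximal correlation}

\begin{proposition}\label{Prop:correlation}
For all $f:\Gamma\to\R$ and $1\le k\le n$, the function $U=f(w_n)$ satisfies
\begin{equation}\label{Eq:level}
\sum_{\#J=k}\|U_J\|_2^2\le Ck^2\,\frac{H(n)}{n}\Var U,
\end{equation}
where $C$ depends only on $\mu$.
Consequently, $R(w_n,w_n^\star)^2\le CH(n)/n$.
\end{proposition}

\begin{proof}
Let $s:=\lceil(n-k)/(k+1)\rceil$.
Fix $1\le i\le n-s$ and $1\le j\le k$, and let $G:=\{i+1,\dots,i+s\}$.
Let $U'$ be the sum of those $U_J$ for which $J$ has exactly $j-1$ elements smaller than $i$.

The function $U'$ is obtained from $U$ by a linear operator acting only on the first $i-1$ coordinates.
Hence, once the coordinates outside $\{i\}\cup G$ are fixed, $U'$ is a function of the product $x_i(x_{i+1}\cdots x_{i+s})$.
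Let $\mathbf E_G$ denote the average over the coordinates in $G$.
Lemma \ref{Lem:two} (2) with $B=\mu_s$ and \eqref{Eq:beta} give
\[
\Var_{x_i}(\mathbf E_GU')\le C\beta_{s+1}\,\mathbf E_G\Var_{x_i}U'.
\]
Integrating over the other coordinates, we obtain
\[
\sum_{\substack{J:\ i\text{ is the $j$-th element of }J\\ J\cap G=\emptyset}}\|U_J\|_2^2\le C\beta_{s+1}\sum_{J:\ i\text{ is the $j$-th element of }J}\|U_J\|_2^2.
\]
Sum this over $i$ and $j$.
Each non-empty $J$ occurs at most $k$ times on the right.
Thus the sets $J$ of size $k$ in which some element is immediately followed by $s$ positions of $\{1,\dots,n\}\setminus J$ have total weight at most $Ck\beta_{s+1}\Var U$.

The reflected measure $g\mapsto\mu(g^{-1})$ has rigid support and the same entropies.
Hence the same bound holds with ``preceded'' in place of ``followed''.
The complement of a set of size $k$ consists of $k+1$ possibly empty gaps, one of which has length at least $s$.
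So every such set is of one of the two kinds.
Since $n/(k+1)\le s+1\le n$, one has $\beta_{s+1}\le(k+1)H(n)/n$ by \eqref{Eq:beta}.
This proves \eqref{Eq:level}.

If $U=f(w_n)$ and $U^\star=f^\star(w_n^\star)$ have variance at most $1$, then \eqref{Eq:cov} and \eqref{Eq:level} yield
\[
|\Cov(U,U^\star)|\le C\Big(\frac{H(n)}n\Big)^{1/2}\sum_{k\ge1}k(1-\rho)^k,
\]
which is the second claim.
\end{proof}

\subsection{Total variation}

\begin{proposition}\label{Prop:TV}
If $\supp\mu^\star$ is also rigid, then \eqref{Eq:mainTV} holds for all $n\ge1$.
\end{proposition}

\begin{proof}
Fix $n$, a set $E\subset\Gamma\times\Gamma^\star$ and $\lambda\in(0,1]$, and let $\psi(t):=t+\lambda t^2$.
For $0\le i\le n$, let $\Gc_i:=\sigma(w_n^\star,\omega_{\le i})$ and
\[
f_i(z):=\sum_xA_i(x)\mathbf 1_E(xz,w_n^\star),\qquad\Psi_i:=\sum_z\mu_{n-i}(z)\,\psi(f_i(z)).
\]
These are $\Gc_i$-measurable, and $0\le f_i\le1$.
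Since $w_n$ and $w_n^\star$ are independent given $\omega_{\le n}$,
\begin{equation}\label{Eq:ends}
\Eb\Psi_n\ge\Eb f_n(\id)=\pi_n(E),\qquad\Eb\Psi_0\le(\mu_n\times\mu_n^\star)(E)+\lambda.
\end{equation}

Fix $1\le i\le n$, and define the $\Gc_{i-1}$-measurable quantities
\[
V(g):=\sum_z\mu_{n-i}(z)\,\psi(f_{i-1}(gz)),\qquad\Ec:=\sum_z\mu_{n-i}(z)\Var_{g\sim\mu}f_{i-1}(gz).
\]
Then $\Psi_{i-1}=\sum_g\mu(g)V(g)$.
If $\omega_i=(g,g^\star)$, then $f_i(z)=f_{i-1}(gz)$ and $\Psi_i=V(g)$.
If $\omega_i=\circ$, then $f_i(z)=\sum_g\mu(g)f_{i-1}(gz)$ and $\Psi_i=\Psi_{i-1}-\lambda\Ec$.
As $\psi$ is $3$-Lipschitz on $[0,1]$, Lemma \ref{Lem:two} (2) and \eqref{Eq:beta} give
\begin{equation}\label{Eq:oscV}
(\osc V)^2\le C\beta_{n+1-i}\,\Ec.
\end{equation}

Next we compute the law of $\omega_i$ given $\Gc_{i-1}$.
Let
\[
P_{g^\star}:=A^\star_{i-1}*\delta_{g^\star}*\mu^\star_{n-i},\qquad\overline P:=A^\star_{i-1}*\mu^\star*\mu^\star_{n-i},\qquad r(g^\star):=\frac{P_{g^\star}(w_n^\star)}{\overline P(w_n^\star)}.
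\]
Given $\omega_{<i}$, the law of $w_n^\star$ is $\overline P$.
It is still $\overline P$ if in addition $\omega_i=\circ$, and it is $P_{g^\star}$ if in addition $\omega_i=(g,g^\star)$.
By Bayes' formula,
\[
\Pb(\omega_i=\circ\mid\Gc_{i-1})=\rho,\qquad\Pb(\omega_i=(g,g^\star)\mid\Gc_{i-1})=(1-\rho)\pi_0(g,g^\star)r(g^\star).
\]
Let $K_i:=\sum_{g^\star}\mu^\star(g^\star)(r(g^\star)-1)^2$.
Since $\pi_0$ has marginals $\mu$ and $\mu^\star$, it follows that
\begin{align*}
\Eb[\Psi_i-\Psi_{i-1}\mid\Gc_{i-1}]
&=-\rho\lambda\Ec+(1-\rho)\sum_{g,g^\star}\pi_0(g,g^\star)\big(r(g^\star)-1\big)\big(V(g)-\Psi_{i-1}\big)\\
&\le-\rho\lambda\Ec+K_i^{1/2}\osc V\le\frac C\lambda\,\beta_{n+1-i}K_i.
\end{align*}
The last step uses \eqref{Eq:oscV} and maximizes over $\Ec\ge0$.
Further, $\Eb[K_i\mid\omega_{<i}]=\sum_{g^\star}\mu^\star(g^\star)\chi^2(P_{g^\star},\overline P)$.
Lemmas \ref{Lem:two} (1) and \ref{Lem:alpha} and \eqref{Eq:beta}, applied to the second coordinate, show that $\Eb K_i\le C\alpha_i^\star\beta^\star_{n+1-i}$.

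Summing over $i$ and using \eqref{Eq:ends} and \eqref{Eq:Chebyshev}, we obtain
\[
\pi_n(E)-(\mu_n\times\mu_n^\star)(E)\le\lambda+\frac{C\Sigma}{\lambda},\quad\text{where }\Sigma:=\frac{H^\star(n)}{n}\sum_{j=1}^n\beta_j\beta_j^\star.
\]
This holds for all $E$ and all $\lambda\in(0,1]$.
If $\Sigma\le1$, optimizing in $\lambda$ gives the claim; if $\Sigma>1$, the claim is trivial.
\end{proof}

\subsection{Proofs of Theorems \ref{Thm:product}, \ref{Thm:entropy}, \ref{Thm:characterization} and \ref{Thm:TV}}

\begin{proof}[Proof of Theorem \ref{Thm:product}]
Let $I_n$, $R_n$ and $t_n$ be the mutual information, the maximal correlation and the total variation distance in the statement.
The pair at time $a+b$ is the coordinatewise product of two independent pairs with laws $\pi_a$ and $\pi_b$.
Hence
\[
I_{a+b}\le I_a+I_b,\qquad t_{a+b}\le t_a+t_b,\qquad R_{a+b}\le\max\{R_a,R_b\}.
\]
The last inequality uses the fact that the maximal correlation of two independent pairs is the larger of their maximal correlations \cite{Witsenhausen}.

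By Lemma \ref{Lem:rigid}, we can fix $k$ such that $\supp\mu_k$ and $\supp\mu_{k+1}$ are rigid; for \eqref{Eq:mainTV} we require the same of $\mu^\star$.
Every large $n$ can be written as $a+b$, where $k$ divides $a$, $k+1$ divides $b$, and $a,b\ge n/3$.
The support of $\pi_k$ is the product of the supports of its marginals, so Propositions \ref{Prop:info}, \ref{Prop:correlation} and \ref{Prop:TV} apply to $\pi_k$ at time $a/k$.
Note that
\[
a/k\ge n/(3k),\qquad H(a)\le H(n),\qquad H(jk)-H((j-1)k)\le k\beta_j,
\]
and similarly for $H^\star$.
Thus $I_a$, $R_a^2$ and $t_a^2$ are bounded by the right hand sides of \eqref{Eq:main} and \eqref{Eq:mainTV}.
The same argument applies to $\pi_{k+1}$ at time $b/(k+1)$.
This proves the theorem for large $n$, and the remaining values are covered by increasing $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:entropy}]
Since $H(w_n^\rho\mid w_n)=H(n)-I(w_n;w_n^\rho)$, the inequality is the first bound in \eqref{Eq:main} for $\pi^\rho$.
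If the walk is Liouville, then $H(n)=o(n)$ and the walk is entropy noise sensitive.
The converse is \cite[Theorem 1.2]{BB}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:characterization}]
The second bound in \eqref{Eq:main} shows that (3) implies (2), and clearly (2) implies (1).
It remains to show that (1) fails if (3) fails; here we adapt the two obstructions in \cite{BB}.

Suppose that there is a non-constant harmonic function $f:\Gamma\to[0,1]$.
Then $\Var f(w_k)>0$ for some $k$, since otherwise $f=f(\id)$ on every $\supp\mu_k$.
For $n\ge k$, it holds that $\Eb[f(w_n)\mid x_1,\dots,x_k]=f(w_k)$.
Hence by \eqref{Eq:covnoise},
\[
\Cov\big(f(w_n),f(w_n^\rho)\big)\ge(1-\rho)^k\Var f(w_k).
\]
The left hand side is a non-negative quadratic form in $f$, and thus convex.
Since $f=\int_0^1\mathbf 1_{\{f>t\}}\,dt$, for each $n\ge k$ the indicator of some set $E_n=\{f>t_n\}$ satisfies the same lower bound.
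So (1) fails.

Suppose next that $\varphi:\Gamma_0\to\R$ is a nonzero homomorphism.
The variable $\varphi(w_p)$ is not constant: its value would have to be $0$ as $\mu_{kp}(\id)>0$ for some $k$, whereas $\supp\mu_p$ generates $\Gamma_0$.
By \eqref{Eq:covnoise}, the vector $(\varphi(w_{kp}),\varphi(w^\rho_{kp}))$ is a sum of $k$ independent copies of a bounded vector with positively correlated coordinates.
By the central limit theorem, the covariance in (1) for the sets $E_{kp}:=\{x\in\Gamma_0:\varphi(x)>\Eb\varphi(w_{kp})\}$ has a positive limit.
So (1) fails again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:TV}]
If the walk is $\ell^1$-noise sensitive, then $\Gamma_0$ has finite abelianization by Theorem \ref{Thm:characterization}.
Conversely, $\beta_j=o(j^{-1/3})$ by \eqref{Eq:beta}, whence $\sum_{j\le n}\beta_j^2=o(n^{1/3})$.
Since $H(n)/n=o(n^{-1/3})$, the right hand side of \eqref{Eq:mainTV} for $\pi^\rho$ tends to $0$.
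\end{proof}

\begin{remark}
Two questions are not settled here.
\begin{enumerate}
\item We do not prove \cite[Conjecture 1.7]{BB} when $\Gamma_0$ has infinite abelianization.
For $\Gamma=\Z$, the first bound in \eqref{Eq:main} is false for $\pi^\rho$, since the mutual information stays bounded away from $0$.
The reason is that a homomorphism to $\R$ vanishes on all rectangles.
\item We do not determine the optimal exponent in Theorem \ref{Thm:TV}.
\end{enumerate}
\end{remark}

\section{Dimension drop on hyperbolic groups}\label{Sec:drop}

Let $\Gamma$ be a non-elementary hyperbolic group with a word metric $d$, and $\mu$ be admissible.
Let $|x|:=d(\id,x)$, and let $(x|y)_z$ denote the Gromov product.
For each $x\in\Gamma$, fix a geodesic $\gamma_x:\{0,\dots,|x|\}\to\Gamma$ from $\id$ to $x$.
By hyperbolicity, every point $z$ lies within distance $(\id|x)_z+C$ of $\gamma_x$.

Since $\Gamma$ is non-amenable, the drift $l:=\inf_n\Eb|w_n|/n$ is positive.
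We use the deviation inequality \cite{MathieuSisto}:
\begin{equation}\label{Eq:deviation}
\Pb\big((\id|w_b)_{w_a}\ge t\big)\le Ce^{-ct}\quad\text{for all $0\le a\le b$ and $t\ge0$}.
\end{equation}
Since $|w_{a+b}|=|w_a|+|w_a^{-1}w_{a+b}|-2(\id|w_{a+b})_{w_a}$, it implies that
\begin{equation}\label{Eq:length}
\Eb|w_{a+b}|\ge\Eb|w_a|+lb-C\quad\text{and}\quad\Var|w_n|\le Cn.
\end{equation}
For the second bound, the standard deviation $\sigma(n)$ of $|w_n|$ satisfies $\sigma(a+b)\le(\sigma(a)^2+\sigma(b)^2)^{1/2}+C$.
Thus $\max_{n\le2^j}\sigma(n)\le C2^{j/2}$ by induction.

\subsection{Entropy at finite times}

\begin{lemma}\label{Lem:log}
It holds that $H(n)\le nh(\mu)+C\log(2n)$ for all $n\ge1$.
\end{lemma}

\begin{proof}
Write $w_n=\gamma_{w_{2n}}(t)z$, where $\gamma_{w_{2n}}(t)$ is the first point of the geodesic closest to $w_n$.
Then $t\le Cn$, and $\Eb|z|\le C$ by \eqref{Eq:deviation}.
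As $\Gamma$ has at most exponential growth, $H(z)\le C$.
Hence
\[
2H(n)-H(2n)=H(w_n\mid w_{2n})\le H(t)+H(z)\le C\log(2n).
\]
Apply this with $2^jn$ in place of $n$, divide by $2^{j+1}$, and sum over $j\ge0$.
\end{proof}

\subsection{A statistic which can be read from the endpoint}
A {\bf homogeneous quasimorphism} is a function $\varphi:\Gamma\to\R$ such that $\varphi(x^j)=j\varphi(x)$ for all $j\in\Z$ and
\[
D_\varphi:=\sup_{x,y\in\Gamma}|\varphi(xy)-\varphi(x)-\varphi(y)|<\infty.
\]
Such a function is Lipschitz for $d$.
These functions form an infinite dimensional space \cite{EpsteinFujiwara}, on which $\varphi\mapsto\lim_n\Eb\varphi(w_n)/n$ is a linear functional.
Fix a nonzero $\varphi$ in its kernel.
The sequence $\Eb\varphi(w_n)$ is additive up to an error $D_\varphi$, whence $|\Eb\varphi(w_n)|\le D_\varphi$.
Changing one increment changes $\varphi(w_n)$ by a bounded amount.
The Azuma--Hoeffding inequality therefore gives
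\begin{equation}\label{Eq:subgaussian}
\Eb\exp\big(\theta(\varphi(w_n)-\Eb\varphi(w_n))\big)\le\exp(C\theta^2n)\quad\text{for all $\theta\in\R$}.
\end{equation}

\begin{lemma}\label{Lem:stable}
For every $\rho\in[0,1)$ there exists a constant $c>0$ such that $\Cov(\varphi(w_n),\varphi(w_n^\rho))\ge cn$ for all large $n$.
\end{lemma}

\begin{proof}
By homogeneity, there is an element $g\in\Gamma_0$ with $\varphi(g)\ge3D_\varphi+1$.
Choose $q$ such that $\supp\mu_q$ contains $\id$ and $g$.
For all $x,y\in\Gamma$, it holds that $\varphi(xgy)-\varphi(xy)\ge1$.
Hence the conditional expectation of $U=\varphi(w_n)$ given $q$ consecutive increments has variance at least a constant $c>0$.
This variance is the sum of $\|U_J\|_2^2$ over the non-empty subsets $J$ of those $q$ positions.
Taking $\lfloor n/q\rfloor$ disjoint blocks, we see from \eqref{Eq:covnoise} that the covariance is at least $c(1-\rho)^q\lfloor n/q\rfloor$.
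\end{proof}

For a large integer $k$, let $n:=k^{10}$ and $L:=k^9$.
For $1\le j\le k-1$, let
\[
Z_j:=\frac{\varphi(w_{(j-1)L}^{-1}w_{jL})-\Eb\varphi(w_L)}{\sqrt L}\quad\text{and}\quad z_j(x):=\Eb[Z_j\mid w_n=x].
\]
The $Z_j$ are independent, centered and uniformly subgaussian by \eqref{Eq:subgaussian}.

\begin{lemma}\label{Lem:read}
It holds that $\max_j\|Z_j-z_j(w_n)\|_2\to0$ as $k\to\infty$.
\end{lemma}

\begin{proof}
For $a=jL$ with $1\le j\le k-1$, let
\[
M_a:=\lfloor\Eb|w_a|\rfloor\quad\text{and}\quad y_a:=\gamma_{w_n}\big(\min\{M_a,|w_n|\}\big),
\]
and let $y_0:=\id$.
Each $y_a$ is a function of $w_n$.
Let $s:=k^6$.
The following three events have probability tending to $1$, uniformly in $a$:
\begin{enumerate}
\item $|w_{a-s}|\le M_a\le|w_{a+s}|$;
\item $(\id|w_n)_{w_b}\le(\log n)^2$ for all $b\le n$;
\item $|\varphi(w_b)-\varphi(w_a)|\le n^{1/3}$ for all $b$ with $|b-a|\le s$.
\end{enumerate}
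The first follows from \eqref{Eq:length} and Chebyshev's inequality, since $n/s^2\to0$.
The second follows from \eqref{Eq:deviation} and a union bound.
The third follows from \eqref{Eq:subgaussian} and a union bound, since $n^{2/3}/s=n^{1/15}$.

Suppose that all three hold.
As the increments are bounded, (1) provides a time $b$ with $|b-a|\le s$ and $\big||w_b|-M_a\big|\le C$.
By (2), the point $w_b$ is within $C(\log n)^2$ of $\gamma_{w_n}$, and hence $d(w_b,y_a)\le C(\log n)^2$.
By (3), it follows that $|\varphi(y_a)-\varphi(w_a)|\le2n^{1/3}$ for large $k$.
Since $n^{1/3}=o(\sqrt L)$,
\[
Z_j-\frac{\varphi(y_{jL})-\varphi(y_{(j-1)L})}{\sqrt L}\to0\quad\text{in probability, uniformly in $j$}.
\]
The $Z_j$ have uniformly bounded fourth moments.
Truncating the last fraction at a large constant thus gives a function of $w_n$ which is arbitrarily close to $Z_j$ in $L^2$ for all large $k$, uniformly in $j$.
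The conditional expectation $z_j(w_n)$ is at least as close.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:hyperbolic}}

\begin{proof}
Keep $n=k^{10}$, and let $F(x,y):=\sum_{j=1}^{k-1}z_j(x)z_j(y)$.
By Lemmas \ref{Lem:stable} and \ref{Lem:read}, for all large $k$,
\[
\Eb F(w_n,w_n^\rho)\ge ck.
\]
Let $w'$ be an independent copy of the walk $w$, with corresponding variables $Z_j'$.
Then $F(w_n,w_n')$ is the conditional expectation of $\sum_jZ_jZ_j'$ given $(w_n,w_n')$.
By Jensen's inequality and \eqref{Eq:subgaussian}, for all small enough $\theta>0$,
\[
\Eb e^{\theta F(w_n,w_n')}\le\prod_{j=1}^{k-1}\Eb e^{\theta Z_jZ_j'}\le\big(\Eb e^{C\theta^2Z_1^2}\big)^{k-1}\le e^{C\theta^2k}.
\]
The variational formula for relative entropy gives
\[
I(w_n;w_n^\rho)\ge\theta\,\Eb F(w_n,w_n^\rho)-\log\Eb e^{\theta F(w_n,w_n')}\ge(c\theta-C\theta^2)k.
\]
Fixing a small $\theta$, we obtain $I(w_n;w_n^\rho)\ge cn^{1/10}$ for all large $k$.
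By subadditivity of entropy and Lemma \ref{Lem:log},
\[
h(\pi^\rho)\le\frac{2H(n)-I(w_n;w_n^\rho)}{n}\le2h(\mu)+\frac{C\log(2n)-cn^{1/10}}{n}.
\]
The right hand side is less than $2h(\mu)$ for large $k$.

Finally, $\dim\nu_\mu=h(\mu)/l$, and by \cite[Theorems 1.1 and 1.2]{TanakaDC},
\[
\dim\nu_{\pi^\rho}=\frac{h(\pi^\rho)}{l}\quad\text{and}\quad\dim\nu_{\pi^\rho}^\eta=\frac{h(\pi^\rho)-h(\mu)}{l}\quad\text{for $\nu_\mu$-almost every $\eta$}.
\]
The statements on dimensions follow.
\end{proof}

\end{document}
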